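\documentclass[reqno,12pt]{amsart}

\usepackage{enumitem}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{OP}[theorem]{Open Problem}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\J{\mathbf{J}}
\def\m{\mathbf{m}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Almost all Furstenberg measures]{Absolute continuity of almost all supercritical Furstenberg measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiply independent random matrices drawn with fixed probabilities from $g_1,\dots,g_k\in\SL_2(\R)$, and let $\nu$ be the law of the limiting direction. This measure is singular when the entropy $h$ of the walk is less than twice its Lyapunov exponent $\chi$ (Ledrappier, 1983). We prove that it is absolutely continuous for almost all $(g_1,\dots,g_k)$ such that $h>2\chi$.

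There are corresponding results for polynomial one-parameter families of matrices and for analytic families of iterated function systems on the line. No transversality condition is needed. The underlying principle is that, for a random analytic function $\xi$ and almost every $t$ at which $\xi(t)$ has a singular law, the number $\xi(t)$ determines the function $\xi$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a finitely supported probability measure on $\SL_2(\R)$. Assume that $\mu$ is \emph{non-elementary}, i.e., that the group generated by its support is unbounded and preserves no nonempty finite subset of $\C\cup\{\infty\}$. Let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$, and put $G_n=\gamma_1\cdots\gamma_n$. Almost surely the limits
\[
  \chi=\lim_{n\to\infty}\frac1n\log\|G_n\|,\qquad
  \xi=\lim_{n\to\infty}G_n\cdot\infty
\]
exist, where matrices act by M\"obius transformations. The \emph{Lyapunov exponent} $\chi$ is a positive constant. The law $\nu$ of $\xi$ is the \emph{Furstenberg measure}. It is the only probability measure with $\mu*\nu=\nu$, and consequently it is either singular or absolutely continuous. The following is known about which case occurs.
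\begin{itemize}
\item The measure $\nu$ is exact-dimensional, and
\begin{equation}\label{eq:ledrappier}
  \dim\nu=\frac{h_F}{2\chi},\qquad h_F=H(\gamma_1)-H(\gamma_1\mid\xi),
\end{equation}
where $H$ is Shannon entropy (Ledrappier~\cite{Led}, Hochman--Solomyak~\cite{HS}). The \emph{Furstenberg entropy} $h_F$ is at most the asymptotic entropy
\[
  h=\lim_{n\to\infty}\frac1nH(\mu^{*n})
\]
(Kaimanovich--Vershik~\cite{KV}). Hence $\nu$ is singular if $h<2\chi$.
\item If distinct products of length $n$ are exponentially separated, then $\dim\nu=\min(1,h/2\chi)$ (Hochman--Solomyak~\cite{HS}). This covers matrices with algebraic entries, and almost all tuples of positive matrices (Solomyak--Takahashi~\cite{ST}).
\item Absolute continuity holds for almost all parameters with $h>2\chi$ in certain families of nonnegative matrices that satisfy a transversality condition (Simon--Solomyak--Urba\'nski~\cite{SSU}, B\'ar\'any--Pollicott--Simon~\cite{BPS}). It also holds in explicit examples with algebraic entries and $h/\chi$ large (Bourgain~\cite{Bou12}, Kittle~\cite{Kit}).
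\end{itemize}
By analogy with Solomyak's theorem on Bernoulli convolutions~\cite{Sol}, one expects absolute continuity almost everywhere in the whole region $h>2\chi$. To our knowledge this has been open even for positive matrices. Transversality has been verified only in parts of the region, and the methods that replace it for self-similar measures~\cite{SS,SSS,KO} use a convolution structure which $\nu$ lacks.

Our main theorem confirms the expectation. In order to include symmetric walks, we fix a measure on the free group $F_k$ and vary the images of the generators. A tuple $g\in\SL_2(\R)^k$ defines a homomorphism $F_k\to\SL_2(\R)$, and we write $\chi(g)$ and $\nu_g$ for the exponent and the Furstenberg measure of the image walk.

\begin{theorem}\label{thm:main}
Let $\mu$ be a finitely supported probability measure on $F_k$ whose support generates a non-abelian subgroup, and let $h$ be its asymptotic entropy. The following hold for Haar-almost all $g\in\SL_2(\R)^k$.
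\begin{enumerate}[label=(\roman*)]
\item If $h\leq2\chi(g)$ then $\dim\nu_g=h/2\chi(g)$.
\item If $h>2\chi(g)$ then $\nu_g$ is absolutely continuous.
\end{enumerate}
\end{theorem}

When $\mu$ gives weights $p_1,\dots,p_k$ to the generators, $h$ is simply $-\sum p_i\log p_i$. The region in (ii) always contains a neighbourhood of $\mathrm{SO}(2)^k$.

We deduce this from a statement about curves. A finitely supported probability measure $\mu$ on $\SL_2(\R[t])$ can be evaluated at any $z\in\C$. Let $U\subset\C$ be the set of $z$ for which the result is non-elementary. The definitions above apply equally to complex matrices, so $\chi(z)$, $\nu_z$ and $h_F(z)$ are defined for $z\in U$.

\begin{theorem}\label{thm:family}
Assume that $U$ is nonempty, and let $h^*=\sup_{z\in U}h_F(z)$. For almost all $t\in\R$ we have
\[
  \dim\nu_t=\min\big(1,h^*/2\chi(t)\big),
\]
and $\nu_t$ is absolutely continuous if $h^*>2\chi(t)$.
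\end{theorem}

Thus a single parameter without overlaps is enough to identify the threshold for the entire family. The mechanism is easiest to state for analytic functions, where it involves no dynamics.

\begin{theorem}\label{thm:analytic}
Let $\xi$ be a random real-analytic function on a compact interval. For almost every $t$ such that the law of $\xi(t)$ is singular, the function $\xi$ is almost surely determined by its value $\xi(t)$.
\end{theorem}

Our method is modelled on the work of Eberhard and Varj\'u~\cite{EV} on the walk $X_{n+1}=aX_n+b_n$. When its entropy rate exceeds $\frac12\log a$, they show that it mixes modulo a typical $q$ as soon as its entropy passes $\log q$. Their idea is to prune the measure until it is flat, and only then to average its $l^2$ norm over $q$. In \cite[Section~6]{EV} the pruning is done at all scales together, and frequencies with denominator about $a^w$ are controlled by flatness at the scale $a^{2w}$. For us the parameter $t$ replaces the modulus, and the angle at which two graphs of $\xi$ cross replaces the denominator. Flatness, which in \cite{EV} comes from the Shannon--McMillan--Breiman theorem, needs a different source. The steps are as follows.
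\begin{enumerate}
\item Suppose that some derivative $\xi^{(r)}(t)$, $r\geq2$, is not determined by the lower ones. We can then move around the space of jets by changing from one curve to another. This lets us prune the measure so that it is flat at every scale.
\item We average the $L^2$ norm of the pruned measure over $t$. Crossings at angle $\rho$ are controlled by flatness at the scale $\rho^2$, and their contributions are summable. The case $r=1$ is simpler. So if the law is singular, $\xi(t)$ determines all the derivatives.
\item The derivatives determine the function. This needs an argument for matrix products, where $\xi$ is in general not even continuous in $t$.
\item Hence a typical singular parameter has $h_F(t)=h^*$. By \eqref{eq:ledrappier} this is impossible when $h^*>2\chi(t)$.
\end{enumerate}

Several other ideas are borrowed. The case $r=1$ is a weak form of the theorem of Alberti, Cs\"ornyei and Preiss~\cite{ACP} that planar null sets have a tangent field. De Philippis, Marchese, Merlo, Pinamonti and Rindler~\cite{DMMPR} study measures on Carnot groups that decompose along horizontal curves, and we expect that their results could replace our elementary steps (1) and (2). Step (1) is an instance of Christ's method of refinements~\cite{Chr}. The count of crossings extends that of Peres and Solomyak~\cite{PS}, and higher derivatives in the parameter were used by Hochman~\cite{Hoc} to obtain separation. Step (3) belongs to the theory of quasi-analyticity by rapid approximation, due to Bernstein, Beurling and Gonchar.

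We give three applications. First let $X$ and $I$ be compact intervals, and let $\psi_1,\dots,\psi_k:X\times I\to X$ be real-analytic with $0<|\partial_x\psi_i|<1$. Write $\psi_{i,t}=\psi_i(\cdot,t)$. Choose $\omega_1,\omega_2,\dots$ independently from a probability vector $p$, and let $\nu_t$ be the law of
\[
  \xi(\omega,t)=\lim_{n\to\infty}\psi_{\omega_1,t}\circ\dots\circ\psi_{\omega_n,t}(x).
\]
Let $\Lambda(t)=-\sum_ip_i\int\log|\psi_{i,t}'|\,d\nu_t$.

\begin{corollary}\label{cor:ifs}
Assume that distinct sequences $\omega$ give distinct functions $\xi(\omega,\cdot)$. Then $\nu_t$ is absolutely continuous for almost all $t$ with $H(p)>\Lambda(t)$.
\end{corollary}

The other two applications concern uniform measures on pairs of matrices.

\begin{corollary}\label{cor:examples}
For each of the following pairs, $\nu_t$ is absolutely continuous for almost all $t$ with $2\chi(t)<\log2$:
\begin{enumerate}[label=(\roman*)]
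\item $\begin{pmatrix}t+\lambda&-1\\1&0\end{pmatrix}$ and $\begin{pmatrix}t-\lambda&-1\\1&0\end{pmatrix}$, for any fixed $\lambda>0$;
\item $\begin{pmatrix}1&0\\1&1\end{pmatrix}$ and $\begin{pmatrix}1&t\\1&1+t\end{pmatrix}$.
\end{enumerate}
\end{corollary}

The first pair is the Anderson--Bernoulli model at energy $t$. For small $\lambda$ the condition holds on the whole spectrum $[-2-\lambda,2+\lambda]$, by upper semicontinuity of $\chi$. Bourgain~\cite{Bou14} obtained smooth densities in the bulk of the spectrum for certain small algebraic $\lambda$.

The second pair gives the random continued fractions of Lyons~\cite{Lyo}. Here $\chi$ increases with $t>0$, and $2\chi$ reaches $\log2$ at $t_c=0.2688\dots$, beyond which Lyons proved singularity. Absolute continuity was shown in \cite{SSU} for almost all $t\in(0.215,t_c)$. The corollary gives it for almost all $t\in(0,t_c)$.

\subsection{Notation}

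Lebesgue measure is written $|\cdot|$, and $\Delta(z,R)$ is the closed disc in $\C$ with centre $z$ and radius $R$. For $S\subset\Omega\times I$ we put $S_\omega=\{t:(\omega,t)\in S\}$. The relations $X\ll Y$ and $X=O(Y)$ both mean $|X|\leq CY$. The constant may depend on the data fixed at that point of the argument, but never on the scales $\rho$, $\delta$ or the lengths $n$, $m$.

\subsection{Organization of the paper}

Section~\ref{sc:pruning} states a general theorem on random jets and carries out the pruning. The theorem is proved in Section~\ref{sc:L2}. In Section~\ref{sc:derivatives} we attach a random jet to a family of matrix products, and in Section~\ref{sc:quasi} we show that the jet at one parameter determines the limit point at the others. The results stated above are deduced in Section~\ref{sc:entropy}, and Section~\ref{sc:OP} lists some remaining questions.

\section{Pruning via the jet group}\label{sc:pruning}

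Let $(\Omega,\P)$ be a standard Borel probability space, let $I$ be a bounded interval, and let $\m$ be the product of $\P$ and Lebesgue measure on $\Omega\times I$. Let $\xi_0,\xi_1,\dots$ be real Borel functions on $\Omega\times I$. A Borel set $S\subset\Omega\times I$ is a \emph{Whitney set} if for each $r\geq0$ there is $K\geq1$ such that $|\xi_j|\leq K$ on $S$ and
\begin{equation}\label{eq:whitney}
  \Big|\xi_j(\omega,t')-\sum_{i=0}^{r-j}\xi_{j+i}(\omega,t)\frac{(t'-t)^i}{i!}\Big|\leq K|t'-t|^{r+1-j}
\end{equation}
for all $0\leq j\leq r$, all $\omega$, and all $t,t'\in S_\omega$. We call $(\xi_j)$ a \emph{random jet} if some increasing sequence of Whitney sets covers almost all of $\Omega\times I$.

\begin{theorem}\label{thm:jets}
Let $(\xi_j)$ be a random jet, and let $Z\subset\R^2$ be a Borel set of area zero. There are Borel functions $F_j:\R^2\to\R$ such that $\xi_j=F_j(t,\xi_0)$ for all $j$ at $\m$-almost every point where $(t,\xi_0)\in Z$.
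\end{theorem}

Fix $r\geq1$ and write
\[
  \pi(\omega,t)=\big(t,\xi_0(\omega,t),\dots,\xi_{r-1}(\omega,t)\big).
\]
Say that a Whitney set $S$ \emph{branches at order $r$} if there are disjoint compact intervals $I_1,I_2$ such that the two measures $\pi_*(\m|_{S\cap\{\xi_r\in I_i\}})$ are not mutually singular. Their minimum $\sigma$ is then nonzero, and
\begin{equation}\label{eq:two-ways}
  \sigma=\pi_*(w_1\m)=\pi_*(w_2\m),
\end{equation}
where $0\leq w_i\leq1$ and $w_i$ vanishes outside $S\cap\{\xi_r\in I_i\}$. By subdividing, we may replace $I_1$ and $I_2$ by subintervals as short as we please.

A \emph{$\rho$-box} is a set of the form
\[
  \{(t,x_0,x_1):|t-t_0|\leq\rho,\ |x_0-\ell(t)|\leq\rho^2,\ |x_1-\ell'|\leq\rho\},
\]
where $\ell$ is an affine function. A Whitney set $S$ is \emph{flat} if
\begin{equation}\label{eq:flat}
  \P\big(\exists t\in S_\omega:\ (t,\xi_0(\omega,t),\xi_1(\omega,t))\in R\big)\ll\rho^{5/2}
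\end{equation}
uniformly over all $\rho>0$ and all $\rho$-boxes $R$. Any exponent greater than $2$ would serve. In this section we prove the following.

\begin{proposition}\label{prop:pruning}
A Whitney set that branches at some order $r\geq2$ has a flat subset of positive measure.
\end{proposition}

Fix such a set $S$, the constant $K$ in \eqref{eq:whitney}, and the intervals $I_1,I_2$, which we may take inside $[-K,K]$. We regard $\pi$ as a map to the group $\J=\R\times\R^r$ with multiplication
\[
  (t,x)(s,y)=(t+s,\ e^{sL}x+y),\qquad L(x_0,\dots,x_{r-1})=(x_1,\dots,x_{r-1},0).
\]
Lebesgue measure is invariant under left and right translations. The dilations
\[
  D_\rho(t,x)=(\rho t,\rho^rx_0,\rho^{r-1}x_1,\dots,\rho x_{r-1})
\]
are automorphisms and make $\J$ a Carnot group. We fix a Carnot--Carath\'eodory metric on $\J$. It is left-invariant, it induces the usual topology, and $D_\rho$ multiplies it by $\rho$. Its balls $B(p,\rho)=pB_\rho$, where $B_\rho=D_\rho B_1$, have volume proportional to $\rho^Q$, with $Q=1+r(r+1)/2$.

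For $c,s\in\R$ let
\[
  \phi_c(s)=\Big(s,\frac{cs^r}{r!},\frac{cs^{r-1}}{(r-1)!},\dots,cs\Big)\in\J.
\]
If a polynomial has constant $r$th derivative $c$, then right multiplication by $\phi_c(s)$ takes its $(r-1)$-jet at $t$ to its $(r-1)$-jet at $t+s$. Our curves move in nearly the same way. Indeed, let $|c|\leq K$, $0\leq s\leq1$ and $0<\rho\leq\eta\leq1$, and suppose that
\[
  t,t'\in S_\omega,\qquad|\xi_r(\omega,t)-c|\leq\eta,\qquad s\leq(t'-t)/\rho\leq s+\eta.
\]
Then \eqref{eq:whitney} gives
\begin{equation}\label{eq:step}
  \pi(\omega,t')\in\pi(\omega,t)\,D_\rho V_c(s),
\end{equation}
where $V_c(s)$ is the open Euclidean ball of radius $C\eta$ about $\phi_c(s)$, and $C$ depends only on $r$ and $K$.

The next lemma says that this motion transports mass. It matters that the constant $4$ is independent of $\eta$.

\begin{lemma}\label{lem:transport}
Let $\sigma=\pi_*(w\m)$, where $0\leq w\leq1$ and $w$ vanishes outside $S\cap\{|\xi_r-c|\leq\eta\}$. For every Borel set $E\subset\J$ with $\sigma(E)>0$ there are $\rho_0>0$ and a Borel set $E'$ with $\sigma(E')>0$ such that
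\[
  \sigma(X\cap E')\leq4\,\sigma\big((X\cdot D_\rho V_c(s))\cap E\big)
\]
for all Borel $X\subset\J$, all $s\in[0,1]$ and all $\rho\leq\rho_0$.
\end{lemma}

\begin{proof}
Let $v=w\cdot(1_E\circ\pi)$, so that $\pi_*(v\m)=\sigma|_E$. Let $T$ be the set of $(\omega,t)$ such that $v(\omega,t)>0$ and
\[
  \frac1{\eta\rho}\int_{t+\rho s}^{t+\rho(s+\eta)}v(\omega,t')\,dt'\geq\frac12v(\omega,t)
  \qquad(0\leq s\leq1,\ 0<\rho\leq\rho_0).
\]
Every Lebesgue point of $v(\omega,\cdot)$ at which $v>0$ has this property once $\rho_0$ is small. We can therefore choose $\rho_0\leq\eta$ so that $T$ carries more than half of the mass of $v\m$. The density of $\pi_*(1_Tv\m)$ with respect to $\sigma$ vanishes outside $E$ and has integral greater than $\sigma(E)/2$. Hence it is at least $1/2$ on a set $E'$ with $\sigma(E')>0$. Now
\begin{align*}
  \sigma(X\cap E')&\leq2\int_T(1_X\circ\pi)\,v\,d\m\\
  &\leq4\int_T1_X(\pi(\omega,t))\,\frac1{\eta\rho}\int_{t+\rho s}^{t+\rho(s+\eta)}v(\omega,t')\,dt'\,d\m(\omega,t).
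\end{align*}
By \eqref{eq:step}, the integrand vanishes unless $\pi(\omega,t')\in X\cdot D_\rho V_c(s)$. Integrating first in $t$ gives the result.
\end{proof}

\begin{lemma}\label{lem:frostman}
If $I_1,I_2$ are replaced by sufficiently short subintervals for which $S$ still branches, then the measure $\sigma$ in \eqref{eq:two-ways} charges a compact set $A$ such that
\[
  \sigma(A\cap B(p,\rho))\ll\rho^{Q-1/4}\qquad(p\in A,\ \rho>0).
\]
\end{lemma}

\begin{proof}
For $a\in I_1$ and $b\in I_2$, let $c_0,c_1,\dots,c_r$ be the alternating sequence $a,b,a,\dots$, and define
\[
  \Phi(s)=\phi_{c_0}(s_0)\phi_{c_1}(s_1)\cdots\phi_{c_r}(s_r)\qquad(s\in[0,1]^{r+1}).
\]
Put $\tau_i=s_0+\dots+s_{i-1}$. Then $\Phi(s)$ is the $(r-1)$-jet at $\tau_{r+1}$ of the polynomial
\[
  x\mapsto\frac1{r!}\Big(ax^r+(b-a)\sum_{i=1}^r(-1)^{i-1}(x-\tau_i)^r\Big).
\]
The polynomials $(x-\tau_i)^{r-1}$, $1\leq i\leq r$, are linearly independent when the $\tau_i$ are distinct, so $\Phi$ is a local diffeomorphism in the interior of the cube. By compactness, the volume of its image is bounded below uniformly in $a$ and $b$.

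Let $0<\theta<1$. Choose a maximal set of points $\Phi(s)$ for which the sets $B_{2\theta}\Phi(s)$ are disjoint. The corresponding sets $B_{4\theta}\Phi(s)$ cover the image of $\Phi$, so there are $\gg\theta^{-Q}$ of them. They all lie in a ball $B_{C_1}$. Here the constants depend only on $r$, $K$ and the original intervals. By uniform continuity there is $\eta=\eta(\theta)>0$ such that
\[
  V_{c_0}(s_0)\cdots V_{c_r}(s_r)\subset B_\theta\Phi(s)
\]
for all $a$, $b$ and $s$.

Now pass to subintervals of length at most $\eta$, and take $a$ and $b$ in them. By \eqref{eq:two-ways}, Lemma~\ref{lem:transport} applies to $\sigma$ both with $c=a$ and with $c=b$. Apply it with $c=c_r,c_{r-1},\dots,c_0$ in turn, starting from $E=\J$ and using each output $E'$ as the next input. We obtain a set $E_0$ with $\sigma(E_0)>0$ such that, for all $p$, all $s$ and all small $\rho$,
\[
  \sigma(B(p,\theta\rho)\cap E_0)\leq4^{r+1}\sigma\big(p\,D_\rho(B_{2\theta}\Phi(s))\big).
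\]
Write $\sigma'=\sigma|_{E_0}$. Summing over the disjoint sets chosen above, we get
\begin{equation}\label{eq:decay}
  \sigma'(B(p,\theta\rho))\leq C_2\theta^Q\sigma(B(p,C_1\rho)),
\end{equation}
where $C_1$ and $C_2$ are independent of $\theta$.

To iterate this we need the same measure on both sides. Let $\sigma''=\sigma-\sigma'$. We claim that for $\sigma'$-almost every $p$,
\begin{equation}\label{eq:vitali}
  \sigma''(B(p,\rho))\leq\sigma'(B(p,5\rho))\qquad\text{for all small }\rho.
\end{equation}
Take an open set $O\supset E_0$ with $\sigma''(O)<\eps$. By the Vitali covering lemma, the points of $E_0$ at which \eqref{eq:vitali} fails are covered by balls $B(p_i,5\rho_i)$ such that the $B(p_i,\rho_i)$ are disjoint, lie in $O$, and violate the inequality. These points thus have $\sigma'$-measure at most $\sum_i\sigma''(B(p_i,\rho_i))<\eps$. This proves the claim.

Put $\vartheta=\theta/(5C_1)$, and choose $\theta$ at the outset so small that $2C_2\theta^Q\leq\vartheta^{Q-1/4}$. By \eqref{eq:decay} and \eqref{eq:vitali}, for $\sigma'$-almost every $p$ and all small $\rho$,
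\[
  \sigma'(B(p,\vartheta\rho))\leq\vartheta^{Q-1/4}\sigma'(B(p,\rho)).
\]
Hence $\sigma'(B(p,\rho))\leq C(p)\rho^{Q-1/4}$ for all $\rho$. Take for $A$ a compact subset of $E_0$ of positive measure on which $C(p)$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pruning}]
Let $\sigma$ and $A$ be as in Lemma~\ref{lem:frostman}. Let $R$ be a $\rho$-box, and let $A_R$ be the set of points of $A$ whose first three coordinates lie in $R$. We first show that
\begin{equation}\label{eq:box}
  \sigma(A_R)\ll\rho^{7/2}.
\end{equation}
We may assume that $\rho\leq1$ and that $A_R$ is nonempty, so the slope $\ell'$ of the box is bounded. Let $\delta=\rho^2$, and take a maximal $\delta$-separated subset of $A_R$ for the metric of $\J$. The balls of radius $\delta/3$ about its points are disjoint. They lie within Euclidean distance $O(\delta)$ of $A_R$, and so in a set of volume $O(\rho\cdot\rho^2\cdot\rho)$. There are therefore $O(\rho^4\delta^{-Q})$ points, and $\sigma(A_R)\ll\rho^4\delta^{-1/4}$. This is \eqref{eq:box}.

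Choose $\kappa>0$ so that $S''=\{w_1\geq\kappa\}\cap\pi^{-1}(A)$ has positive measure. By the Lebesgue density theorem there are $\kappa'>0$ and a Borel set $S'\subset S''$ of positive measure such that
\[
  |S''_\omega\cap[t-\rho,t+\rho]|\geq\kappa'\rho\qquad((\omega,t)\in S',\ \rho\leq1).
\]
Suppose that $(t,\xi_0,\xi_1)\in R$ for some $t\in S'_\omega$. By \eqref{eq:whitney}, for every $t'\in S''_\omega$ with $|t'-t|\leq\rho$, the corresponding point lies in the $O(\rho)$-box $R'$ with the same $t_0$ and $\ell$. So the probability in \eqref{eq:flat}, for the set $S'$, is at most
\[
  \frac{\m(S''\cap\pi^{-1}(A_{R'}))}{\kappa'\rho}\leq\frac{\sigma(A_{R'})}{\kappa\kappa'\rho}\ll\rho^{5/2}.\qedhere
\]
\end{proof}

\section{The \texorpdfstring{$L^2$}{L2} argument}\label{sc:L2}

In this section we prove Theorem~\ref{thm:jets}. Consider a finite measure $d\lambda_t(x)\,dt$ on $I\times\R$, and let
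\[
  \mathcal E(\delta)=\frac1\delta\int_I(\lambda_t\times\lambda_t)\{(x,y):|x-y|\leq\delta\}\,dt.
\]
The functions $\delta^{-1}\lambda_t([x,x+\delta])$ converge weakly to the measure, and their squared $L^2$ norms are at most $\mathcal E(\delta)$. So the measure is absolutely continuous if $\mathcal E(\delta)$ is bounded along a sequence $\delta\to0$.

Let $S$ be a Whitney set, and let $K$ be its constant for $r=1$. For $u,v\in\Omega$ write $f_j(t)=\xi_j(u,t)-\xi_j(v,t)$.

\begin{lemma}\label{lem:crossing}
Let $J$ be an interval of length at most $\rho/(4K)$. The set of $t\in J\cap S_u\cap S_v$ with $|f_0(t)|\leq\delta$ and $|f_1(t)|\geq\rho$ has measure at most $4\delta/\rho$.
\end{lemma}

\begin{proof}
For two points $t,t'$ of the set, \eqref{eq:whitney} gives
\[
  2\delta\geq|f_0(t')-f_0(t)|\geq\rho|t'-t|-2K|t'-t|^2\geq\tfrac12\rho|t'-t|.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:L2}
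If $S$ is flat, then the image of $\m|_S$ under $(t,\xi_0)$ is absolutely continuous.
\end{proposition}

\begin{proof}
For this measure,
\[
  \mathcal E(\delta)=\frac1\delta\iint\big|\{t\in S_u\cap S_v:|f_0(t)|\leq\delta\}\big|\,d\P(v)\,d\P(u).
\]
Let $\delta=4^{-k}$. We fix $u$ and split the inner integral according to the size of $|f_1(t)|$. The range $|f_1|\geq1$ contributes $O(1)$ by Lemma~\ref{lem:crossing}.

Let $\rho\in\{2^{-1},\dots,2^{-k}\}$, and cover $I$ by $O(1/\rho)$ intervals $J$ of length $\rho/(4K)$. If $J$ meets $S_u$, choose $t_0\in J\cap S_u$ and put
\[
  \ell(t)=\xi_0(u,t_0)+\xi_1(u,t_0)(t-t_0).
\]
Suppose that $t\in J\cap S_u\cap S_v$ satisfies $|f_0(t)|\leq\delta$ and $|f_1(t)|\leq2\rho$. As $\delta\leq\rho^2$, the point $(t,\xi_0(v,t),\xi_1(v,t))$ lies in the $O(\rho)$-box defined by $t_0$ and $\ell$. By flatness, the set of $v$ for which there is such a $t$ has probability $O(\rho^{5/2})$.

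Together with Lemma~\ref{lem:crossing}, this shows that the range $\rho\leq|f_1|<2\rho$ contributes
\[
  \ll\frac1\delta\cdot\frac1\rho\cdot\rho^{5/2}\cdot\frac\delta\rho=\rho^{1/2}.
\]
For the remaining range $|f_1|<2^{-k}$ we take $\rho=2^{-k}$ and bound the measure in each $J$ by $|J|$. The contribution is $O(\delta^{-1}\rho^{5/2})=O(\rho^{1/2})$. The sum over $\rho$ is bounded independently of $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jets}]
Let $Y=\{(\omega,t):(t,\xi_0)\in Z\}$. By induction, it suffices to show for each $r\geq1$ that $\xi_r$ is a function of $\pi$ almost everywhere on $Y$. Suppose not, and disintegrate $\m|_Y$ over $\pi$. For a set of fibres of positive measure, the conditional law of $\xi_r$ is not a point mass. For each such fibre there are disjoint compact intervals $I_1,I_2$ with rational endpoints, and a member $S$ of the exhausting sequence, such that the conditional measure charges both sets $S\cap\{\xi_r\in I_i\}$. One of these countably many choices works for a set of fibres of positive measure. Then $S\cap Y$ branches at order $r$.

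If $r\geq2$, Propositions~\ref{prop:pruning} and~\ref{prop:L2} produce a nonzero absolutely continuous measure carried by $Z$, which is absurd.

If $r=1$, the measure $\sigma$ in \eqref{eq:two-ways} is itself a measure on $Z$. Using one of its two representations for each factor of $\lambda_t\times\lambda_t$, we have
\[
  \mathcal E(\delta)=\frac1\delta\iiint w_1(u,t)\,w_2(v,t)\,1_{|f_0(t)|\leq\delta}\,dt\,d\P(u)\,d\P(v).
\]
Here $|f_1|\geq\dist(I_1,I_2)$ wherever the integrand is nonzero, so $\mathcal E(\delta)\ll1$ by Lemma~\ref{lem:crossing}. This gives the same contradiction.
\end{proof}

We will use the theorem in the following form.

\begin{corollary}\label{cor:jets}
Let $(\xi_j)$ be a random jet, and let $\nu_t$ be the law of $\xi_0(\cdot,t)$. For almost every $t$ such that $\nu_t$ is singular, each $\xi_j(\cdot,t)$ is almost surely a Borel function of $\xi_0(\cdot,t)$.
\end{corollary}

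\begin{proof}
Let $Z$ be the Borel set of $(t,x)$ for which $2^k\nu_t([x-2^{-k},x+2^{-k}])$ is unbounded in $k$. By the differentiation theorem for measures, its slice at each $t$ is null and carries the singular part of $\nu_t$. Apply Theorem~\ref{thm:jets} and Fubini's theorem.
\end{proof}

\section{Derivatives of the limit point}\label{sc:derivatives}

Let $\mu$ and $U\neq\emptyset$ be as in Theorem~\ref{thm:family}, and let $(\Omega,\P)$ be the space of sequences $\omega=(\gamma_1,\gamma_2,\dots)$ with the product measure. Write $(p_n,q_n)$ for the first column of $G_n=\gamma_1\cdots\gamma_n$. These are polynomials of degree at most $dn$, for some $d\geq1$ depending on $\mu$. Let $x_n=p_n/q_n=G_n\cdot\infty$. Since $\det G_{n-1}=1$, the polynomial $p_{n-1}q_n-p_nq_{n-1}$ is the lower left entry of $\gamma_n$. Hence
\begin{equation}\label{eq:increment}
  |x_n-x_{n-1}|\ll|q_nq_{n-1}|^{-1}
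\end{equation}
on bounded subsets of $\C$.

We need two standard facts about non-elementary measures on $\SL_2(\C)$. The first is that $\chi$ is positive and continuous on $U$ (see \cite{FK,BQ}). The second is the law of large numbers for matrix coefficients (see \cite{GR,BQ}), which we apply to the transposed walk. It states that for every $z\in U$, almost surely
\begin{equation}\label{eq:LLN}
  \frac1n\log|q_n(\omega,z)|\to\chi(z).
\end{equation}
We call $z\in U$ \emph{regular} for $\omega$ if \eqref{eq:LLN} holds. In that case $x_n(\omega,z)$ converges, by \eqref{eq:increment}. The limit $\xi(\omega,z)$ has law $\nu_z$.

\begin{lemma}\label{lem:U}
The set $U$ is open and connected, and it contains all but finitely many real numbers.
\end{lemma}

\begin{proof}
A subgroup of $\SL_2(\C)$ is non-elementary if and only if it contains two loxodromic elements with no common fixed point. This is an open condition. Choose $a,b$ in the group generated by $\supp\mu$ that form such a pair at some parameter. Then the polynomial $P=\tr(a^2b^2a^{-2}b^{-2})-2$ is nonzero.

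Where $P(z)\neq0$, the matrices $a^2,b^2$ have no common fixed point, so the group preserves no point or pair of points. A group that preserves a larger finite set is finite. Thus such a $z$ lies in $U$ provided that the group is unbounded. This is automatic for real $z$, since bounded subgroups of $\SL_2(\R)$ are abelian.

The group is also unbounded if $\tr a(z)\notin[-2,2]$. This condition defines a dense open subset of $\C$, which is connected by the maximum principle. It remains connected when the zeros of $P$ are removed. So $U$ has a dense connected subset.
\end{proof}

\begin{lemma}\label{lem:good}
Almost every pair $(\omega,t)\in\Omega\times\R$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item The point $t$, almost every real number, and almost every point of $U$ are regular for $\omega$.
\item For all large $n$, the polynomial $q_n$ has no zero in $\Delta(t,n^{-3})$.
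\item For every $\eps>0$ there is $R>0$ such that $\|G_n\|\leq e^{(\chi(t)+\eps)n}$ on $\Delta(t,R)$ for all large $n$.
\item For every $\eps>0$ there is $M$ such that $t$ is a density point of
\[
  \{t'\in\R:e^{(\chi(t)-\eps)n}\leq|q_n(t')|\leq e^{(\chi(t)+\eps)n}\text{ for all }n\geq M\}.
\]
\end{enumerate}
\end{lemma}

We call such a pair \emph{good}.

\begin{proof}
Part (a) follows from \eqref{eq:LLN} and Fubini's theorem. For (b), if $q_n\neq0$ then the real points within $n^{-3}$ of its zeros have measure $O(n^{-2})$, so the Borel--Cantelli lemma applies. For (c), choose $k$ and then $R$ so that
\[
  \frac1k\E\log\sup_{\Delta(t,R)}\|G_k\|<\chi(t)+\eps,
\]
and apply the strong law of large numbers to blocks of length $k$. For (d), fix $\omega$ and consider the sets
\[
  \{t':e^{\alpha n}\leq|q_n(t')|\leq e^{\alpha'n}\text{ for all }n\geq M\}
\]
with $\alpha,\alpha'$ rational. There are countably many, so almost every $t$ is a density point of each one that contains it.
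\end{proof}

Fix a bounded interval $I$. For large $N$ let $S_N$ be the set of $(\omega,t)\in\Omega\times I$ such that, for all $n\geq N$, we have $|q_n(t)|\geq e^{n/N}$ and $q_n$ has no zero in $\Delta(t,n^{-3})$. These sets increase with $N$, and each good pair with $t\in I$ lies in one of them.

Let $(\omega,t)\in S_N$. Factorizing $q_n$, we see that on $\Delta(t,n^{-5})$ the ratio $|q_n(z)/q_n(t)|$ lies between $(1-n^{-2})^{dn}$ and $(1+n^{-2})^{dn}$. Thus
\begin{equation}\label{eq:q-stable}
  \tfrac12|q_n(t)|\leq|q_n(z)|\leq2|q_n(t)|\qquad(z\in\Delta(t,n^{-5}),\ n\geq N).
\end{equation}
It follows that $x_n$ is holomorphic on this disc, and by \eqref{eq:increment} that
\begin{equation}\label{eq:disc}
  |x_n|\ll1\quad(n\geq N),\qquad|x_n-x_{n-1}|\ll e^{-2n/N}\quad(n>N)
\end{equation}
there. The constants depend only on $N$, $\mu$ and $I$.

\begin{lemma}\label{lem:random-jet}
The limits $\xi_j(\omega,t)=\lim_nx_n^{(j)}(\omega,t)$ exist on $\bigcup S_N$, and each $S_N$ is a Whitney set. Thus $(\xi_j)$ is a random jet with $\xi_0=\xi$.
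\end{lemma}

\begin{proof}
By \eqref{eq:disc} and Cauchy's estimate,
\begin{equation}\label{eq:cauchy}
  \frac1{j!}\big|(x_n-x_{n-1})^{(j)}(t)\big|\ll n^{5j}e^{-2n/N},
\end{equation}
uniformly in $j$. So the limits exist and are bounded on $S_N$.

Suppose that $F$ is holomorphic with $|F|\leq B$ on $\Delta(t,\rho)\cup\Delta(t',\rho)$. Then the left side of \eqref{eq:whitney}, formed with the derivatives of $F$, is
\[
  O_r\big(B\rho^{-r-1}|t'-t|^{r+1-j}\big).
\]
This follows from Taylor's theorem if $|t'-t|\leq\rho/2$, and otherwise from Cauchy's estimate for each term separately. Apply it to $x_N$ with $\rho=N^{-5}$, and to each $x_n-x_{n-1}$ with $\rho=n^{-5}$. Since $\sum_nn^{5(r+1)}e^{-2n/N}$ converges, we obtain \eqref{eq:whitney}.
\end{proof}

\section{The quasi-analyticity argument}\label{sc:quasi}

The poles of the functions $x_n$ may accumulate on an interval of the real axis, so $\xi(\omega,\cdot)$ need not be analytic there. Nevertheless it is determined by its jet at a good point.

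\begin{proposition}\label{prop:quasi}
Suppose that $(u,t)$ and $(v,t)$ are good, and that $\xi_j(u,t)=\xi_j(v,t)$ for all $j$. Then $\xi(u,z)=\xi(v,z)$ for every $z\in U$ that is regular for both $u$ and $v$.
\end{proposition}

The tool is the following combination of the Remez inequality with Bernstein's bound for the growth of a polynomial away from a segment (see \cite{BE}).

\begin{theorem}\label{thm:remez}
There is an absolute constant $C_0$ with the following property. Let $0<\eta\leq1/2$, let $J\subset\C$ be a segment, and let $A$ be a polynomial with $|A|\leq1$ on a subset of $J$ of length at least $(1-\eta)|J|$. Then $|A|\leq\exp(C_0\sqrt\eta\deg A)$ at all points within distance $\eta|J|$ of $J$.
\end{theorem}

For the rest of the section we assume the hypotheses of the proposition, and write
\[
  f_n=x_n(u,\cdot)-x_n(v,\cdot),\qquad A_n=f_n\,q_n(u,\cdot)\,q_n(v,\cdot).
\]
Then $A_n$ is a polynomial of degree at most $2dn$. Let $f=\lim f_n$ wherever the limit exists. We spread the vanishing of $f$ in three stages: to a shrinking disc, to a set of positive measure, and to all of $U$.

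\begin{lemma}\label{lem:small-disc}
For every $\beta\in(0,1)$ there is $c>0$ such that $|A_n|\leq e^{(2\chi(t)-c)n}$ on $\Delta(t,n^{-\beta})$ for all large $n$.
\end{lemma}

\begin{proof}
Choose $N$ with $(u,t),(v,t)\in S_N$, and put $j_0=n/(5N\log n)$. If $j\leq j_0$ and $m\geq n\geq3$ then $m^{5j}\leq e^{m/N}$. As the two jets agree, \eqref{eq:cauchy} gives
\[
  \frac1{j!}|f_n^{(j)}(t)|\ll\sum_{m>n}m^{5j}e^{-2m/N}\ll e^{-n/N}\qquad(j\leq j_0).
\]
For $j>j_0$ the left side is $O(n^{5j})$, by \eqref{eq:disc}. Summing the Taylor series, we find that on $\Delta(t,n^{-6})$
\[
  |f_n|\ll e^{-n/N}+n^{-j_0}\ll e^{-n/(5N)}.
\]
By \eqref{eq:LLN} and \eqref{eq:q-stable}, it follows that
\[
  \tfrac1n\log|A_n|\leq2\chi(t)-\tfrac1{5N}+o(1)\qquad\text{on }\Delta(t,n^{-6}).
\]
On the other hand $|A_n|\leq2\|G_n(u,\cdot)\|\,\|G_n(v,\cdot)\|$, so by Lemma~\ref{lem:good}(c),
\[
  \tfrac1n\log|A_n|\leq2\chi(t)+o(1)\qquad\text{on }\Delta(t,n^{-\beta/2}).
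\]
Apply Hadamard's three circles theorem at the radius $n^{-\beta}$. The inner circle has weight $(\beta/2)/(6-\beta/2)>\beta/12$, so we may take $c=\beta/(60N)$.
\end{proof}

\begin{lemma}\label{lem:positive-measure}
The function $f$ vanishes on a subset of $\R$ of positive measure.
\end{lemma}

\begin{proof}
Write $\chi=\chi(t)$ and $J_R=[t-R,t+R]$. Choose $\eta\leq1/2$ with $2dC_0\sqrt\eta\leq\chi/2$, and put $\beta=\frac12\log_2(1+\eta)$. Let $c$ be given by Lemma~\ref{lem:small-disc}, and let $\eps=\min(c/4,\chi/20)$. By Lemma~\ref{lem:good}(d) there are $M$, $R_0>0$ and a bounded set $W\subset\R$ such that
\[
  |W\cap J_R|\geq(1-\eta)|J_R|\qquad(R\leq R_0),
\]
and such that $|q_m(u,\cdot)|$ and $|q_m(v,\cdot)|$ lie between $e^{(\chi-\eps)m}$ and $e^{(\chi+\eps)m}$ on $W$ for all $m\geq M$. By \eqref{eq:increment}, $f$ is defined on $W$, and
\begin{equation}\label{eq:approx}
  |f-f_m|\ll e^{-2(\chi-\eps)m}\qquad\text{on }W.
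\end{equation}

Let $\mathcal P(m,R)$ be the statement that $|f|\leq e^{-2\chi m}$ on $W\cap J_R$. We claim that for $R\leq R_0$ and all large $m$,
\begin{equation}\label{eq:spread}
  \mathcal P(m,R)\implies\mathcal P(m/2,(1+\eta)R).
\end{equation}
Indeed, $\mathcal P(m,R)$ and \eqref{eq:approx} give $|A_m|\ll e^{4\eps m}$ on $W\cap J_R$. By Theorem~\ref{thm:remez}, $|A_m|\ll e^{(4\eps+\chi/2)m}$ on $J_{(1+\eta)R}$. Dividing by the two factors $q_m$ and using \eqref{eq:approx} again, we get
\[
  |f|\ll e^{(6\eps-3\chi/2)m}\leq e^{-6\chi m/5}\qquad\text{on }W\cap J_{(1+\eta)R}.
\]
The constants do not depend on $R$, so \eqref{eq:spread} follows.

By Lemma~\ref{lem:small-disc}, $|f_n|\leq e^{-cn/2}$ on $W\cap J_{n^{-\beta}}$ for large $n$. With \eqref{eq:approx}, this gives $\mathcal P(m,n^{-\beta})$ for some power of two $m\gg n$. Apply \eqref{eq:spread} until the radius exceeds $R_0$. The number $j$ of steps satisfies $(1+\eta)^j\ll n^\beta$, which means $2^j\ll\sqrt n$. So the first argument of $\mathcal P$ remains $\gg\sqrt n$ throughout. Letting $n\to\infty$, we conclude that $f=0$ on $W\cap J_{R_0}$.
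\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quasi}]
Let $\mathcal R$ be the set of points regular for both $u$ and $v$. It has full area in $U$ and full length in $\R$. Let $\mathcal K\subset U$ be compact, let $\chi_0=\min_{\mathcal K}\chi>0$, and choose $\eta\leq1/2$ with $2dC_0\sqrt\eta\leq\chi_0$. We claim the following.
\begin{itemize}
\item[($*$)] If $J\subset\mathcal K$ is a segment and $f$ vanishes on a subset of $J\cap\mathcal R$ of length greater than $(1-\eta)|J|$, then $f$ vanishes at each point of $\mathcal R\cap\mathcal K$ within distance $\eta|J|$ of $J$.
\end{itemize}
By Egorov's theorem we may assume that \eqref{eq:LLN} holds uniformly on the subset, for both $u$ and $v$. There \eqref{eq:increment} gives
\[
  |f_m(z)|=|f_m(z)-f(z)|\leq e^{-2\chi(z)m+o(m)},
\]
so $|A_m|\leq e^{o(m)}$. By Theorem~\ref{thm:remez}, $|A_m|\leq e^{\chi_0m+o(m)}$ within distance $\eta|J|$ of $J$. At a point of $\mathcal R\cap\mathcal K$ in this region we therefore have $|f_m|\leq e^{-\chi_0m+o(m)}\to0$. This proves ($*$).

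Let $O$ be the open set of points of $U$ near which $f$ vanishes on $\mathcal R$. It is nonempty, by ($*$) applied to a short interval about a density point of the set in Lemma~\ref{lem:positive-measure}.

Suppose that $z\in O$ and $\mathcal K=\Delta(z,2R_1)\subset U$. If $\Delta(z,R)\subset O$ with $R\leq R_1$, then ($*$) applies to almost every diameter of this disc, and shows that $\Delta(z,(1+\eta)R)\subset O$. Repeating this gives $\Delta(z,R_1)\subset O$. Hence $O$ is closed in $U$, and $O=U$ by Lemma~\ref{lem:U}.
\end{proof}

\section{The entropy argument}\label{sc:entropy}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
By Corollary~\ref{cor:jets} and Lemmas~\ref{lem:good} and~\ref{lem:random-jet}, almost every $t$ for which $\nu_t$ is singular has two properties: the pair $(\omega,t)$ is almost surely good, and all the $\xi_j(\cdot,t)$ are almost surely functions of $\xi(\cdot,t)$. Fix such a $t$, and let $z\in U$.

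Let $u$ and $v$ be two samples from $\P$ that share the value of $\xi(\cdot,t)$ and are conditionally independent given this value. Almost surely they satisfy the hypotheses of Proposition~\ref{prop:quasi}, and $z$ is regular for both. So $\xi(u,z)=\xi(v,z)$ almost surely. In other words, $\xi(\cdot,z)$ is almost surely a function of $\xi(\cdot,t)$.

Now $h_F(z)$ is the mutual information between $\gamma_1(z)$ and $\xi(\cdot,z)$. This is also the mutual information between $\gamma_1$ and $\xi(\cdot,z)$, because the limit point depends on $\gamma_1$ only through $\gamma_1(z)$. The same applies at $t$. Applying a function cannot increase mutual information, so $h_F(z)\leq h_F(t)$. As $z$ was arbitrary, $h_F(t)=h^*$, and \eqref{eq:ledrappier} gives
\[
  \frac{h^*}{2\chi(t)}=\dim\nu_t\leq1.
\]
Thus for almost all $t$ with $h^*>2\chi(t)$ the measure $\nu_t$ is not singular, and so it is absolutely continuous. Finally, whenever $\nu_t$ is absolutely continuous we have $\dim\nu_t=1$ and $h^*\geq h_F(t)=2\chi(t)$. So the dimension formula holds in that case too.
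\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The polynomial map
\[
  (a,b,c)\mapsto\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\b&1\end{pmatrix}\begin{pmatrix}1&c\\0&1\end{pmatrix}
\]
is a diffeomorphism from $\{b\neq0\}$ onto an open subset of $\SL_2(\R)$ of full measure. We use it to parametrize tuples $g$ by $\R^{3k}$. Choose $y_0\in\R^{3k}$ for which the tuple freely generates a Schottky group.

At $y_0$ there is an equivariant homeomorphism from the boundary $\partial F_k$ onto the limit set, and it carries the hitting measure of the walk to the Furstenberg measure. The space $\partial F_k$ with the hitting measure is the Poisson boundary~\cite{Kai}. The Furstenberg entropy of the Poisson boundary equals $h$, and that of any stationary measure is at most $h$~\cite{KV}. Hence $h_F=h$ at $y_0$, and $h_F\leq h$ at all real or complex parameters.

For every direction $y$, Theorem~\ref{thm:family} therefore applies to the line $y_0+ty$ with $h^*=h$. The set of tuples for which Theorem~\ref{thm:main} fails is Borel, and it meets each of these lines in a null set. Integration in polar coordinates shows that it is null.
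\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Let $I$ be the interval. The derivatives $\xi^{(j)}$ form a random jet, with Whitney sets
\[
  \{\omega:\ \sup\nolimits_I|\xi^{(j)}|\leq N^{j+1}j!\text{ for all }j\}\times I.
\]
An analytic function is determined by its derivatives at one point, so the theorem follows from Corollary~\ref{cor:jets}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ifs}]
For $t$ in a small complex neighbourhood of $I$, the maps $\psi_{i,t}$ contract a complex neighbourhood of $X$ into itself. So each $\xi(\omega,\cdot)$ is a uniform limit of holomorphic functions near $I$, and is analytic. By Theorem~\ref{thm:analytic} and the hypothesis, for almost every $t$ with $\nu_t$ singular the value $\xi(\omega,t)$ determines $\omega$ almost surely. The formula of Feng and Hu~\cite{FH} states that
\[
  \dim\nu_t=\frac{H(p)-H(\omega_1\mid\xi(\cdot,t))}{\Lambda(t)}.
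\]
For these $t$ the conditional entropy vanishes, so $H(p)\leq\Lambda(t)$. Since $\nu_t$ is the unique stationary measure, it is absolutely continuous whenever it is not singular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
By Theorem~\ref{thm:family}, it is enough to find one non-elementary parameter at which $\xi$ determines $\gamma_1$, for then $h^*=\log2$.

In (i) take $t$ large. The maps $x\mapsto t\pm\lambda-1/x$ are hyperbolic with no common fixed point, and they send $[t-2\lambda,t+2\lambda]$ to disjoint subintervals.

In (ii) take $t=2$. The first map is parabolic with fixed point $0$, which the second map moves, so the measure is non-elementary. The two maps send $[0,1]$ to $[0,1/2]$ and $[2/3,3/4]$.
\end{proof}

\section{Open problems}\label{sc:OP}

Our use of the Lebesgue density theorem makes the argument qualitative. It bounds the exceptional set only in measure, and it gives an $L^2$ density only after pruning. For homogeneous self-similar measures, much smaller exceptional sets are known~\cite{SS}.

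\begin{OP}
In Theorem~\ref{thm:family}, does the set of $t$ with $h^*>2\chi(t)$ and $\nu_t$ singular have Hausdorff dimension zero?
\end{OP}

Corollary~\ref{cor:examples}(i) does not settle the regularity of the density of states, whose singular part could live on the exceptional energies.

\begin{OP}
Is the density of states of the Anderson--Bernoulli model absolutely continuous for almost all small $\lambda$?
\end{OP}

For a random curve in a space of higher dimension, branching may occur in some directions only. One should then expect absolute continuity just along those directions.

\begin{OP}
Let $d\geq3$. Is the Furstenberg measure on the projective space of $\R^d$ absolutely continuous for almost all tuples in $\SL_d(\R)$ whose Lyapunov dimension exceeds $d-1$?
\end{OP}

\end{document}
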